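\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\lin}{lin}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}

\title[Faces of symmetric polytopes via random flags]{An Exponential Improvement toward Kalai's $3^d$ Conjecture via Random Flags}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kalai's $3^d$ conjecture, a combinatorial counterpart of the symmetric Mahler inequality, asserts that an origin-symmetric $d$-polytope has at least $3^d$ non-empty faces. The bound valid for all polytopes has exponential rate $2^d$. We prove that every origin-symmetric $d$-polytope has at least
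\[
(9/4)^d
\]
non-empty faces. The main ingredient is an entropy inequality for a uniformly random flag of an arbitrary polytope. It also shows that a $d$-polytope with $f$ non-empty faces has at most $d!\,f^{2.39}$ flags, with an exponent independent of the dimension.
\end{abstract}

\maketitle

\section{Introduction}

The symmetric Mahler inequality
\begin{equation}\label{eq:mahler}
|K|\,|K^\circ|\ge \frac{4^d}{d!},\qquad K=-K\subset\R^d,
\end{equation}
expresses the principle that cubes, cross-polytopes and the other Hanner polytopes are the smallest symmetric convex bodies. Iriyeh--Shibata \cite{IS} proved it for $d=3$. Chen--Li--Xi--Xu \cite{CLXXs,CLXX} found another proof in that dimension, in which shadow systems reduce the problem to counting vertices, edges and facets. A proof in all dimensions appeared in the recent manuscript \cite{OAI}.

For the face numbers themselves, the same principle is a conjecture made by Kalai \cite{Kalai} in 1989. Let $f(P)$ be the number of non-empty faces of a polytope $P$, including $P$. The \emph{$3^d$ conjecture} states that
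\begin{equation}\label{eq:kalai}
f(P)\ge 3^d\qquad\text{for every $d$-polytope } P=-P .
\end{equation}
All Hanner polytopes give equality.

For simplicial and simple polytopes, \eqref{eq:kalai} follows from a theorem of Stanley \cite{Stanley}, which strengthened work of B\'ar\'any--Lov\'asz \cite{BL}. It was proved for $d\le4$ by Sanyal--Werner--Ziegler \cite{SWZ}, for Hansen polytopes of split graphs in \cite{FHSZ}, for unconditional polytopes by Chambers--Portnoy \cite{CP} and Sanyal--Winter \cite{SW}, and for locally anti-blocking polytopes in \cite{SW}.

Much less is known without additional structure. The inequality of Figiel--Lindenstrauss--Milman \cite{FLM} gives $e^{c\sqrt d}$ vertices or facets. Every $d$-polytope, symmetric or not, has $f(P)\ge2^{d+1}-1$. To our knowledge, no bound $c^d$ with $c>2$ has been established for all symmetric polytopes. Our main result is such a bound.

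\begin{theorem}\label{thm:main}
Every origin-symmetric $d$-polytope $P$ satisfies
\[
f(P)\ge\Bigl(\frac94\Bigr)^d .
\]
\end{theorem}

This falls short of \eqref{eq:kalai}, which we do not prove. On the other hand, an exponential gain over the simplex needs only approximate symmetry.

\begin{theorem}\label{thm:asym}
For every $\lambda\ge1$ there is $c(\lambda)>2$ with the following property. In every dimension $d$, each $d$-polytope $P$ with $0\in\operatorname{int}P$ and $-P\subset\lambda P$ satisfies $f(P)\ge c(\lambda)^d$.
\end{theorem}

The proofs pass through the number $\fl(P)$ of flags, that is, of maximal chains of faces. The first step is the bound
\begin{equation}\label{eq:flag}
\fl(P)\ge 2^d\,d!\qquad (P=-P),
\end{equation}
which was also conjectured by Kalai. Its relation to \eqref{eq:mahler} was explained by Faifman--Vernicos--Walsh \cite{FVW}. We obtain it by adapting the holomorphic method of \cite{OAI}. In particular, the idea of Lemma~\ref{lem:feasible}, which combines powers of a conformal map, a Lelong number estimate and the Cauchy--Binet formula, comes from that work. We give a complete proof of \eqref{eq:flag} but claim no priority for it.

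The new step is the passage from flags to faces. The difficulty is that a face may lie in very many flags. Even for fixed $d$, it appears to be unknown whether $\fl(P)\le C_df(P)$, a question usually attributed to B\'ar\'any. We use an entropy inequality, Proposition~\ref{prop:key}, which involves no symmetry. It says roughly that if a typical face of rank $b$ is covered by many faces, then there are many faces of rank $b$. The same inequality gives a polynomial form of B\'ar\'any's bound, with one exponent for all dimensions.

\begin{theorem}\label{thm:barany}
Every polytope $P$ of dimension $d\ge2$ satisfies
\[
\fl(P)\le d!\,f(P)^{1+\log4}\le d!\,f(P)^{2.39}.
\]
\end{theorem}

Section~\ref{sec:tools} fixes notation and states the tools we use. Section~\ref{sec:flags} proves the lower bound for flags. Section~\ref{sec:random} proves the entropy inequality, and Section~\ref{sec:count} turns it into an inequality between $\fl(P)$ and $f(P)$. The three theorems are proved in Section~\ref{sec:proof}.

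\section{Basic notations and tools}\label{sec:tools}

Logarithms are natural, and $\lin A$ is the linear span of $A$. The scalar product of $\R^d$ is extended bilinearly to $\C^d$.

The face lattice of a $d$-polytope $P$ includes $\varnothing$ and $P$. The \emph{rank} of a face is its dimension plus one, so the lattice has rank $n=d+1$. A flag is a chain $F_0<F_1<\dots<F_n$ in which $F_i$ has rank $i$. Elements of rank $1$ are \emph{atoms}, and elements of rank $n-1$ are \emph{coatoms}.

We use the following standard facts; see \cite{Ziegler}. Every interval of a face lattice is a face lattice. An interval of rank two has exactly two middle elements. Polarity reverses the face lattice.

The non-empty faces of a Cartesian product are the products of non-empty faces. A flag of a product therefore arises by shuffling flags of the factors, and
\begin{equation}\label{eq:product}
f(P^N)=f(P)^N,\qquad \frac{\fl(P^N)}{(Nd)!}=\Bigl(\frac{\fl(P)}{d!}\Bigr)^N .
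\end{equation}
The face lattice of a join of polytopes is the product of their face lattices. Under joins, ranks add, and both $f+1$ and $\fl/n!$ multiply.

We write $H(X\mid Z)$ for conditional entropy and $I(X;Y\mid Z)$ for conditional mutual information. All random variables in these expressions take finitely many values.

\begin{lemma}\label{lem:jensen}
Suppose that $(X,Y,Z)\in E$ almost surely. Given $Z$, let $X^*$ and $Y^*$ be independent, with the conditional laws of $X$ and $Y$. Then
\[
\PP\bigl((X^*,Y^*,Z)\in E\bigr)\ge e^{-I(X;Y\mid Z)} .
\]
\end{lemma}

\begin{proof}
Let $p$ and $p^*$ be the laws of $(X,Y,Z)$ and $(X^*,Y^*,Z)$. By Jensen's inequality,
\[
p^*(E)\ge\mathbb E_p(p^*/p)\ge\exp\mathbb E_p\log(p^*/p)=e^{-I(X;Y\mid Z)}.\qedhere
\]
\end{proof}

We need one result from complex analysis.

\begin{theorem}[Lelong, Demailly; see {\cite[Chapter III, \S\S5 and 7]{Demailly}}]\label{thm:lelong}
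Let $\Omega\subset\C^d$ be a pseudoconvex open set containing $0$, and let $\Phi:\Omega\to\C^M$ be holomorphic with $\Phi^{-1}(0)=\{0\}$. Suppose that $\{|\Phi|\le r\}$ is compact for every $r<1$, and that $|\Phi(z)|/|z|^m$ is bounded above and below by positive constants near $0$. Then
\[
\int_{\{|\Phi|<1\}}\det(\Phi'^*\Phi')\,dV\ge m^d\,\frac{\pi^d}{d!}.
\]
\end{theorem}

Indeed, by the Lelong--Jensen formula, the quantity
\[
\frac{d!}{\pi^dr^{2d}}\int_{\{|\Phi|<r\}}\det(\Phi'^*\Phi')\,dV
\]
is non-decreasing in $r$. As $r\to0$ it tends to the Lelong number of the constant current $1$ with weight $\log|\Phi|$. By the comparison theorem for Lelong numbers, that number is $m^d$.

\section{Feasible bases and the number of flags}\label{sec:flags}

Let $v_1,\dots,v_M$ span $\R^d$. A $d$-element set $J\subset\{1,\dots,M\}$ is a \emph{basis} if the vectors $v_j$, $j\in J$, are linearly independent. Let $D\subset\C$ be a bounded Jordan domain containing $0$.

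\begin{definition}
For a basis $J$, let $W_j$, $j\in J$, be independent points of $\partial D$ distributed according to harmonic measure from $0$. Let $z\in\C^d$ solve $v_j\cdot z=W_j$ for $j\in J$. We say that $J$ is \emph{feasible} if $v_i\cdot z\in\overline D$ for all $i=1,\dots,M$.
\end{definition}

\begin{lemma}\label{lem:feasible}
We have $\sum_J\PP(J\text{ is feasible})\ge1$, where the sum is over all bases.
\end{lemma}

\begin{proof}
Let $\gamma$ map $D$ conformally onto the unit disc, with $\gamma(0)=0$. Then $\gamma^{-1}$ extends continuously to the closed disc, and it carries the uniform measure on the circle to harmonic measure. Put
\[
\Omega=\{z\in\C^d: v_i\cdot z\in D\text{ for all }i\},\qquad
\Phi(z)=\bigl(\gamma(v_i\cdot z)^m\bigr)_{i=1}^M .
\]
The set $\Omega$ is pseudoconvex, being an intersection of linear preimages of planar domains. The other hypotheses of Theorem~\ref{thm:lelong} hold because the $v_i$ span and $\gamma$ is conformal. By that theorem and the Cauchy--Binet formula,
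\begin{equation}\label{eq:CB}
m^d\frac{\pi^d}{d!}\le\sum_J\int_{\{|\Phi|<1\}}|\det\Phi_J'|^2\,dV,
\qquad \Phi_J=(\Phi_j)_{j\in J}.
\end{equation}
Only bases contribute to this sum.

For a basis $J$, introduce coordinates by $\gamma(v_j\cdot z)=\rho_j^{1/m}e^{i\theta_j}$, $j\in J$, and write $z=z_m(\rho,\theta)$. Then
\[
|\det\Phi_J'|^2\,dV=m^d\prod_{j\in J}\rho_j\,d\rho_j\,d\theta_j .
\]
Since $|\Phi|<1$ implies $\sum_j\rho_j^2<1$, the term of $J$ in \eqref{eq:CB} is at most
\[
m^d\int_{\{\sum\rho_j^2<1\}}\mathbf 1_\Omega\bigl(z_m(\rho,\theta)\bigr)\prod_{j\in J}\rho_j\,d\rho_j\,d\theta_j .
\]
Without the indicator, this integral equals $\pi^d/d!$.

As $m\to\infty$, the point $z_m(\rho,\theta)$ tends to the solution of $v_j\cdot z=\gamma^{-1}(e^{i\theta_j})$, $j\in J$, provided all $\rho_j>0$. If that solution is not feasible, the indicator vanishes for large $m$. Divide \eqref{eq:CB} by $m^d\pi^d/d!$ and apply the reverse Fatou lemma.
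\end{proof}

We apply the lemma to domains that approach a vertical strip. The right side is displaced by amounts of very different orders at different heights. This forces a feasible basis to be adapted to a flag, as in a pulling triangulation.

\begin{proposition}\label{prop:flags}
Let $P$ be a $d$-polytope with $0\in\operatorname{int}P$ and $-P\subset\lambda_0P$. Then
\[
\fl(P)\ge\Bigl(1+\frac1{\lambda_0}\Bigr)^d d!.
\]
In particular, \eqref{eq:flag} holds.
\end{proposition}

\begin{proof}
Let $v_1,\dots,v_M$ be the vertices of $P^\circ$. Then
\[
P=\{x: v_i\cdot x\le1\text{ for all }i\},
\]
and $v_i\cdot x\ge-\lambda_0$ on $P$. Fix $\lambda>\lambda_0$. Put $\psi(t)=2+\tanh t$ and
\[
D_k=\{u+it:\ |t|<k,\ -\lambda<u<1-k^{-\psi(t)}\},\qquad k\ge2 .
\]
These Jordan domains increase to the strip $-\lambda<u<1$.

For each $j$ take an independent planar Brownian motion started at $0$. Let $W_j^k$ and $W_j$ be its exit points from $D_k$ and from the strip. Then $W_j^k\to W_j$ almost surely. On the line $u=1$, the law of $W_j$ is an absolutely continuous measure $\omega$ of mass $\lambda/(1+\lambda)$.

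Let $E_J$ be the event that $J$ is feasible in $D_k$ for infinitely many $k$. Lemma~\ref{lem:feasible} and the reverse Fatou lemma give
\begin{equation}\label{eq:EJ}
\sum_J\PP(E_J)\ge1 .
\end{equation}

\smallskip
\noindent\emph{Step 1: a feasible basis gives a flag.}
Suppose that $E_J$ occurs, and let $k\to\infty$ through feasible values. The solutions $x^k+iy^k$ converge to the solution $x+iy$ of $v_j\cdot(x+iy)=W_j$, $j\in J$.

Feasibility gives $x\in P$, so no $W_j$ with $j\in J$ lies on the line $u=-\lambda$. Thus $v_j\cdot x=1$ for $j\in J$, and
\[
G=\{v\in P^\circ:v\cdot x=1\}
\]
is a facet of $P^\circ$. Outside a null event, the numbers $v_1\cdot y,\dots,v_M\cdot y$ are distinct. Order $J$ as $(j_1,\dots,j_d)$ so that the numbers $t_l=v_{j_l}\cdot y$ satisfy $t_1>\dots>t_d$.

For large $k$, every vertex $v_i$ of $G$ satisfies
\begin{equation}\label{eq:slack}
v_i\cdot(x-x^k)\ge k^{-\psi(v_i\cdot y^k)},\qquad\text{with equality if }i\in J.
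\end{equation}
Write $v_i=\alpha_1v_{j_1}+\dots+\alpha_lv_{j_l}$ with $\alpha_l\ne0$, and call $l$ the \emph{level} of $v_i$. Since $\psi$ is strictly increasing, the left side of \eqref{eq:slack} equals
\[
(\alpha_l+o(1))\,k^{-\psi(v_{j_l}\cdot y^k)} .
\]
Therefore
\begin{equation}\label{eq:level}
\alpha_l>0\qquad\text{and}\qquad v_i\cdot y\ge t_l .
\end{equation}

Set $G_l=G\cap\lin\{v_{j_1},\dots,v_{j_l}\}$, with $G_0=\varnothing$. Then $G_d=G$. If $G_l$ is a face, its vertices are the vertices of $G$ of level at most $l$. By \eqref{eq:level}, the coordinate $\alpha_l$ is then non-negative on $G_l$, so its zero set $G_{l-1}$ is again a face. Hence $G_1\subset\dots\subset G_d$ is a flag of $P^\circ$. Moreover,
\begin{equation}\label{eq:min}
\min\{v_i\cdot y:\ v_i\in G_l\setminus G_{l-1}\}=t_l\qquad(1\le l\le d),
\end{equation}
and the minimum is attained only at $v_{j_l}$.

\smallskip
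\noindent\emph{Step 2: the flag and the numbers $t_l$ determine the ordered basis.}
Suppose that $y$ and $y'$ both satisfy \eqref{eq:min} for the same flag and agree as functionals on $\lin G_{l-1}$. On $\lin G_l$, their difference is a multiple of a functional that is positive on $G_l\setminus G_{l-1}$. The two minima are equal, so the multiple is zero. By induction, $y=y'$. The minimizers in \eqref{eq:min} then determine $(j_1,\dots,j_d)$.

\smallskip
\noindent\emph{Step 3: counting.}
Split each $E_J$ according to the order of the heights. Then $\sum_J\PP(E_J)$ is at most the integral, over $\{t_1>\dots>t_d\}$ and with respect to $\omega^{\otimes d}$, of the number of ordered bases having the properties found in Step~1. By Step~2, this number is at most $\fl(P^\circ)=\fl(P)$ almost everywhere. So \eqref{eq:EJ} gives
\[
1\le\frac{\fl(P)}{d!}\Bigl(\frac\lambda{1+\lambda}\Bigr)^d .
\]
Let $\lambda\downarrow\lambda_0$.
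\end{proof}

\section{An entropy inequality for random flags}\label{sec:random}

In this section the polytope is arbitrary. Let $(F_0,\dots,F_n)$ be a uniformly random flag in a face lattice of rank $n$. If we condition on some of the $F_i$, the parts of the flag between them are independent, uniformly random flags of the corresponding intervals. We use this Markov property throughout.

The first lemma couples an atom to a coatom not above it, while creating little dependence. The matching in its proof is a lattice version of the exchange bijection between two bases of a matroid.

\begin{lemma}\label{lem:coupling}
Consider a face lattice of rank $k\ge2$. Let $p$ and $q$ be the laws of the atom and the coatom of a uniformly random flag. There is a random pair $(A,B)$ with marginal laws $p$ and $q$ such that
\[
A\not\le B\quad\text{almost surely},\qquad I(A;B)\le\log k .
\]
\end{lemma}

\begin{proof}
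For $1\le i\le k-1$, let $\sigma_i$ be the operation on flags that replaces $F_i$ by the other middle element of $[F_{i-1},F_{i+1}]$. It is a bijection, so it preserves the uniform measure.

For a flag $\mathbf F$ and $1\le j\le k$, let $A_j(\mathbf F)$ be the atom of the flag
\[
\mathbf G=\sigma_1\sigma_2\cdots\sigma_{j-1}\mathbf F .
\]
If $\mathbf F$ is uniform, each $A_j(\mathbf F)$ has law $p$. We claim that
\begin{equation}\label{eq:triangular}
A_j\le F_j,\qquad A_j\not\le F_{j-1}.
\end{equation}
We have $G_j=F_j$, which gives the first relation. For $1\le i<j$, the elements $F_i$ and $G_i$ are the two middle elements of $[F_{i-1},G_{i+1}]$, so $G_{i+1}=F_i\vee G_i$. Thus $G_1\le F_{j-1}$ would imply successively $G_2\le F_{j-1},\dots,G_j\le F_{j-1}$. The last of these is false, which proves \eqref{eq:triangular}.

By \eqref{eq:triangular}, the join of any $s$ of the atoms $A_1,\dots,A_k$ has rank at least $s$. The same construction in the reversed lattice assigns coatoms $B_1,\dots,B_k$ to a flag. Each has law $q$, and the meet of any $t$ of them has rank at most $k-t$.

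Take independent uniform flags $\mathbf F$ and $\mathbf F'$. If $s$ of the atoms $A_j(\mathbf F)$ all lie below $t$ of the coatoms $B_i(\mathbf F')$, then $s+t\le k$. By Hall's theorem, we can choose a permutation $\pi$, depending on $(\mathbf F,\mathbf F')$, such that
\[
A_j(\mathbf F)\not\le B_{\pi(j)}(\mathbf F')\qquad\text{for every }j .
\]
Let $U$ be uniform on $\{1,\dots,k\}$ and independent of both flags. Put $A=A_U(\mathbf F)$ and $B=B_{\pi(U)}(\mathbf F')$.

Given the two flags, both $U$ and $\pi(U)$ are uniform. Hence $A$ and $B$ have laws $p$ and $q$. Finally,
\[
\PP(A=\alpha,B=\beta)\le\frac1k\sum_{i,j}\PP\bigl(A_j(\mathbf F)=\alpha,\ B_i(\mathbf F')=\beta\bigr)=k\,p(\alpha)q(\beta),
\]
so $I(A;B)\le\log k$.
\end{proof}

\begin{proposition}\label{prop:key}
For $0\le a<b<c\le n$,
\begin{equation}\label{eq:key}
I(F_{a+1};F_b\mid F_a,F_c)\ \ge\ \log\Bigl(1+\frac{\exp H(F_{b+1}\mid F_b,F_c)}{b-a}\Bigr).
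\end{equation}
\end{proposition}

\begin{proof}
Write
\[
Z=(F_a,F_c),\qquad A=F_{a+1},\qquad B=F_b,\qquad Y=F_{b+1},\qquad k=b-a .
\]
Put $N=\exp H(Y\mid B,Z)$, which is the numerator in \eqref{eq:key}. Given $Z$, let $A^*$ and $B^*$ be independent, with the conditional laws of $A$ and $B$. We bound the probabilities of two complementary events.

Since $A\le B$, Lemma~\ref{lem:jensen} gives
\begin{equation}\label{eq:inc}
\PP(A^*\le B^*)\ge e^{-I(A;B\mid Z)} .
\end{equation}

Next, given $(Z,Y)$, draw $(A',B')$ by applying Lemma~\ref{lem:coupling} to the interval $[F_a,Y]$, which has rank $k+1$. Then $(A',Y,Z)$ has the law of $(A,Y,Z)$, and $(B',Y,Z)$ has the law of $(B,Y,Z)$. Since $A'\not\le B'$, we have $Y=A'\vee B'$. Consequently,
\begin{align*}
H(A',B'\mid Z)&=H(Y\mid Z)+H(A',B'\mid Y,Z)\\
&\ge H(Y\mid Z)+H(B\mid Y,Z)+H(A\mid Y,Z)-\log(k+1)\\
&=H(B\mid Z)+\log N+H(A\mid Y,Z)-\log(k+1).
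\end{align*}
Equivalently,
\[
I(A';B'\mid Z)\le I(A;Y\mid Z)-\log N+\log(k+1).
\]
Lemma~\ref{lem:jensen}, applied to $(A',B',Z)$, now gives
\[
\PP(A^*\not\le B^*)\ge \frac N{k+1}\,e^{-I(A;Y\mid Z)} .
\]
Adding \eqref{eq:inc}, we obtain
\begin{equation}\label{eq:two}
1\ge e^{-I(A;B\mid Z)}+\frac N{k+1}\,e^{-I(A;Y\mid Z)} .
\end{equation}

When $c=b+1$, the face $Y$ is determined by $Z$. Then $N=1$ and $I(A;Y\mid Z)=0$, so \eqref{eq:two} becomes
\[
I(A;B\mid F_a,Y)\ge\log\frac{k+1}k .
\]
For general $c$, the chain rule and the Markov property therefore give
\[
I(A;B\mid Z)=I(A;Y\mid Z)+I(A;B\mid F_a,Y)\ge I(A;Y\mid Z)+\log\frac{k+1}k .
\]
Substituting this in \eqref{eq:two} yields $1\ge e^{-I(A;B\mid Z)}(1+N/k)$, which is \eqref{eq:key}.
\end{proof}

For a simplex, \eqref{eq:key} is an equality for all $a,b,c$. We now record the deviation from this case in a triangular array.

\begin{definition}[Excess]
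For $0\le a$ and $a+2\le c\le n$, let
\[
e(a,c)=I(F_{a+1};F_{c-1}\mid F_a,F_c)-\log\frac{c-a}{c-a-1}.
\]
For $0\le b<n$ and $0<b'\le n$, let
\[
x_b=\exp H(F_{b+1}\mid F_b)-(n-b),\qquad y_{b'}=\exp H(F_{b'-1}\mid F_{b'})-b' .
\]
\end{definition}

Sums of $e(a,c)$ below are restricted to pairs with $c\ge a+2$.

\begin{corollary}\label{cor:array}
All $e(a,c)$ are non-negative, and
\begin{equation}\label{eq:sums}
\log\frac{\fl(P)}{n!}=\sum_{a,c}e(a,c),\qquad
H(F_r)-\log\binom nr=\sum_{a<r<c}e(a,c).
\end{equation}
The row and column sums are
\begin{equation}\label{eq:full}
\sum_c e(b,c)=\log\Bigl(1+\frac{x_b}{n-b}\Bigr),\qquad
\sum_a e(a,b)=\log\Bigl(1+\frac{y_b}{b}\Bigr).
\end{equation}
For $0<b<n$, the partial sums satisfy
\begin{align}
\sum_{c>b}e(a,c)&\ge\log\Bigl(1+\frac{x_b}{n-a}\Bigr)&&(a<b),\label{eq:row}\\
\sum_{a<b}e(a,c)&\ge\log\Bigl(1+\frac{y_b}{c}\Bigr)&&(c>b).\label{eq:col}
\end{align}
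Moreover, $0=y_1\le y_2\le\dots\le y_n$.
\end{corollary}

\begin{proof}
Non-negativity is the case $b=c-1$ of \eqref{eq:key}. Put $h(a,c)=H(F_{a+1}\mid F_a,F_c)$, so that $h(a,a+1)=0$. By the Markov property,
\[
h(a,c)-h(a,c-1)=I(F_{a+1};F_{c-1}\mid F_a,F_c).
\]
Telescoping gives, for $a<b\le n$,
\begin{equation}\label{eq:tele}
h(a,b)=\log(b-a)+\sum_{c\le b}e(a,c).
\end{equation}
Taking $b=n$ gives the first identity in \eqref{eq:full}.

The chain rule gives
\[
\log\fl(P)=\sum_{a<n}h(a,n),\qquad
H(F_r)=\sum_{a<r}\bigl(h(a,n)-h(a,r)\bigr).
\]
Together with \eqref{eq:tele}, these identities prove \eqref{eq:sums}.

The left side of \eqref{eq:key} with $c=n$ is $h(a,n)-h(a,b)$. So \eqref{eq:key} and \eqref{eq:tele} give \eqref{eq:row}. The statements about columns follow by reversing the lattice. Finally, \eqref{eq:col} with $c=b+1$, combined with \eqref{eq:full}, gives $y_{b+1}\ge y_b$.
\end{proof}

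\section{An inequality between flags and faces}\label{sec:count}

By \eqref{eq:sums}, the number of flags is governed by the whole array $e(a,c)$. The number of faces of middle rank controls only a rectangle in it. We use \eqref{eq:row} and \eqref{eq:col} to bound the two remaining triangles in terms of this rectangle.

For $y\ge0$ and $0\le u<v$, define
\[
g(y;u,v)=\int_u^v\log\Bigl(1+\frac yt\Bigr)dt .
\]

\begin{proposition}\label{prop:count}
Let $P$ be a $d$-polytope with $d\ge1$, and put
\[
\delta=\frac1d\log\frac{f(P)}{2^d},\qquad \varphi=\frac1d\log\frac{\fl(P)}{d!}.
\]
There are numbers $0\le\alpha\le\beta$ such that
\begin{align}
g(\alpha;\tfrac12,1)+g(\beta;\tfrac12,\tfrac45)&\le\delta,\label{eq:A}\\
\delta+2g(\alpha;0,\tfrac15)+2g(\beta;\tfrac15,\tfrac12)&\ge\varphi .\label{eq:B}
\end{align}
\end{proposition}

\begin{proof}
Let $Q$ be the join of five copies of $P^N$ and five copies of a polar of $P^N$. Its face lattice is self-dual and has rank $n=10(Nd+1)$. We apply Corollary~\ref{cor:array} to $Q$.

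Put $r=n/2$ and $\tau=n/5$, and define
\[
\varphi_N=\frac1n\log\frac{\fl(Q)}{n!},\qquad
\delta_N=\frac1n\Bigl(H(F_r)-\log\binom nr\Bigr).
\]
By \eqref{eq:product} and the rules for joins,
\[
\frac{\fl(Q)}{n!}=\Bigl(\frac{e^{Nd\varphi}}{Nd+1}\Bigr)^{10},\qquad
H(F_r)\le10\log\bigl(f(P)^N+1\bigr).
\]
Since $\binom nr\ge2^n/(n+1)$, it follows that
\begin{equation}\label{eq:limits}
\varphi_N\to\varphi,\qquad\limsup_{N\to\infty}\delta_N\le\delta .
\end{equation}
Self-duality gives $e(a,c)=e(n-c,n-a)$ and $x_r=y_r$. Set $\alpha_N=y_\tau/n$ and $\beta_N=y_r/n$. Then $0\le\alpha_N\le\beta_N$.

Split the rectangle $a<r<c$ into the parts $a<\tau$ and $\tau\le a<r$. In the first part, apply \eqref{eq:col} with $b=\tau$ to each column. In the second, apply \eqref{eq:row} with $b=r$ to each row. This gives
\[
n\delta_N\ge\sum_{s=r+1}^n\log\Bigl(1+\frac{y_\tau}s\Bigr)+\sum_{s=r+1}^{n-\tau}\log\Bigl(1+\frac{y_r}s\Bigr).
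\]
For $s>r$ and $t\in[s-1,s]$, concavity of the logarithm gives
\[
\log(1+y/s)\ge\frac ts\log(1+y/t)\ge\Bigl(1-\frac1r\Bigr)\log(1+y/t).
\]
Hence
\begin{equation}\label{eq:AN}
\delta_N\ge\Bigl(1-\frac1r\Bigr)\Bigl(g(\alpha_N;\tfrac12,1)+g(\beta_N;\tfrac12,\tfrac45)\Bigr).
\end{equation}

The rest of the array consists of the triangles $c\le r$ and $a\ge r$. They have equal sums by self-duality. Using \eqref{eq:sums}, \eqref{eq:full} and the monotonicity of $y_b$, we get
\begin{equation}\label{eq:BN}
\varphi_N=\delta_N+\frac2n\sum_{b=1}^r\log\Bigl(1+\frac{y_b}b\Bigr)
\le\delta_N+2g(\alpha_N;0,\tfrac15)+2g(\beta_N;\tfrac15,\tfrac12).
\end{equation}
By \eqref{eq:limits} and \eqref{eq:AN}, the numbers $\beta_N$ are bounded. Pass to a subsequence along which $(\alpha_N,\beta_N)$ converges. Then \eqref{eq:limits}, \eqref{eq:AN} and \eqref{eq:BN} give \eqref{eq:A} and \eqref{eq:B}.
\end{proof}

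The constant $9/4$ comes from the following calculation.

\begin{lemma}\label{lem:numeric}
If $0\le\alpha\le\beta$ and $g(\alpha;\frac12,1)+g(\beta;\frac12,\frac45)\le\log\frac98$, then
\[
g(\alpha;0,\tfrac15)+g(\beta;\tfrac15,\tfrac12)<0.2873 .
\]
\end{lemma}

\begin{proof}
Let $\varepsilon=0.11$. With $\ell(t)=t\log t$, we have
\[
g(y;u,v)=\ell(v+y)-\ell(u+y)-\ell(v)+\ell(u).
\]
This gives
\[
g(\varepsilon;\tfrac12,1)=0.070786\ldots,\quad
g(\varepsilon;\tfrac12,\tfrac45)=0.047639\ldots,\quad
g(\varepsilon;0,\tfrac12)=0.287853\ldots,
\]
while $\log\frac98=0.117783\ldots$. Put
\[
\Delta_1=g(\alpha;\tfrac12,1)-g(\varepsilon;\tfrac12,1),\qquad
\Delta_2=g(\beta;\tfrac12,\tfrac45)-g(\varepsilon;\tfrac12,\tfrac45).
\]
The hypothesis implies $\Delta_1+\Delta_2<-0.0006$. Since $\alpha\le\beta$, this forces $\alpha<\varepsilon$, and so $\Delta_1<0$.

Suppose that $u<v\le u'<v'$. The logarithmic derivative of
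\[
\partial_yg(y;u,v)=\int_u^v\frac{dt}{t+y}
\]
is minus a weighted average of $1/(t+y)$ over $[u,v]$. Therefore the ratio $\partial_yg(y;u,v)/\partial_yg(y;u',v')$ is non-increasing in $y$. If $\kappa$ is its value at $\varepsilon$, then $g(y;u,v)-\kappa g(y;u',v')$ is maximal at $y=\varepsilon$.

Apply this to the pair of intervals $[0,\frac15],[\frac12,1]$ and to the pair $[\frac15,\frac12],[\frac12,\frac45]$. The two values of $\kappa$ are
\[
\kappa_1=\frac{\log(31/11)}{\log(111/61)}=1.73\ldots,\qquad
\kappa_2=\frac{\log(61/31)}{\log(91/61)}=1.69\ldots.
\]
Since $\kappa_1>\kappa_2>1$ and $\Delta_1<0$, we obtain
\begin{align*}
g(\alpha;0,\tfrac15)+g(\beta;\tfrac15,\tfrac12)
&\le g(\varepsilon;0,\tfrac12)+\kappa_1\Delta_1+\kappa_2\Delta_2\\
&\le g(\varepsilon;0,\tfrac12)+\kappa_2(\Delta_1+\Delta_2)\\
&<0.28786-0.0006<0.2873 .\qedhere
\end{align*}
\end{proof}

\section{Proof of the main results}\label{sec:proof}

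\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta,\varphi,\alpha,\beta$ be as in Proposition~\ref{prop:count}. Proposition~\ref{prop:flags} gives $\varphi\ge\log2$.

Suppose that $f(P)<(9/4)^d$, that is, $\delta<\log\frac98$. By \eqref{eq:A}, Lemma~\ref{lem:numeric} applies. Then \eqref{eq:B} gives
\[
\log2\le\varphi<0.1178+2\cdot0.2873=0.6924 .
\]
This is impossible, since $\log2=0.6931\ldots$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
Proposition~\ref{prop:flags} gives $\varphi\ge\log(1+1/\lambda)$. By \eqref{eq:A}, we have $\delta\ge0$, and $\alpha\le\beta$ are bounded by a function of $\delta$ alone that tends to $0$ with $\delta$. The same is then true of the left side of \eqref{eq:B}. Hence $\delta\ge\delta_0$ for some $\delta_0>0$ depending only on $\lambda$. Take $c(\lambda)=2e^{\delta_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barany}]
Put $n=d+1\ge3$ and $f=f(P)$. For $0<b<n$, sum \eqref{eq:key} with $c=n$ over all $a<b$. The left sides add up to $H(F_b)$, so
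\[
\log f\ge H(F_b)\ge b\,H(F_{b+1}\mid F_b)-\log b!.
\]
Since $(b!)^{1/b}\le(b+1)/2$, we obtain
\[
H(F_{b+1}\mid F_b)\le\frac{\log f}b+\log\frac{b+1}2 .
\]
By polarity, the same bound holds for $H(F_{n-b-1}\mid F_{n-b})$.

Let $r=\lfloor n/2\rfloor$. Reveal $F_r$ first, then the faces above it in increasing order, and then those below it in decreasing order. The chain rule gives
\[
\log\fl(P)\le\log f+\Bigl(\sum_{b=r}^{n-2}+\sum_{b=n-r}^{n-2}\Bigr)\Bigl(\frac{\log f}b+\log\frac{b+1}2\Bigr).
\]
Using $1/b\le\int_{b-1/2}^{b+1/2}dt/t$, we find
\[
\sum_{b=r}^{n-2}\frac1b+\sum_{b=n-r}^{n-2}\frac1b
\le\log\frac{(n-\frac32)^2}{(r-\frac12)(n-r-\frac12)}
\le\log\frac{4(n-\frac32)^2}{n(n-2)}\le\log4 .
\]
The product of all the factors $(b+1)/2$ is
\[
\frac{((n-1)!)^2}{r!\,(n-r)!\,2^{n-2}}=\frac{(n-1)!}{n\,2^{n-2}}\binom nr\le d!.
\]
Thus $\fl(P)\le d!\,f^{1+\log4}$.
\end{proof}

\begin{remark}
Symmetry enters the proof of Theorem~\ref{thm:main} only through \eqref{eq:flag}. So every $d$-polytope with at least $2^dd!$ flags has at least $(9/4)^d$ faces. In this statement, $9/4$ cannot be replaced by any number larger than $2\sqrt2$.

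To see this, let $d=2m$ and consider the cyclic polytope with $V\ge3m+1$ vertices. Its $h$-vector is symmetric, with
\[
h_i=\binom{V-d-1+i}{i}\qquad(i\le m).
\]
Choose $V$ minimal with $h_m\ge2^d$. Then $h_m\le2^{d+1}$, and $h_{i+1}\ge2h_i$ for $i<m$. The polytope has at least $d!\,h_m\ge2^dd!$ flags, whereas
\[
f=\sum_i h_i2^{d-i}\le(d+1)2^mh_m\le2(d+1)(2\sqrt2)^d .
\]
A proof of the full conjecture \eqref{eq:kalai} must therefore use central symmetry for more than the number of flags.
\end{remark}

\end{document}
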